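\documentclass{amsart}
\usepackage{amsthm, amssymb, amsfonts}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\M}{\mathrm{M}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp threshold for global universality]{Sharp threshold for global universality of cokernels of random integral matrices}
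\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sparsity threshold for universality of the whole cokernel of a random integral matrix. Let $A(n)$ be an $n\times(n+u)$ matrix with independent bounded entries, each lying in any given residue class modulo any prime with probability at most $1-\al_n$. If $n\al_n-\log n\to\infty$, then the probabilities that $\cok(A(n))$ is a given finite group, or is cyclic, converge to their Cohen--Lenstra values. For polynomially bounded entries the same holds above $\log n+2\log\log n-\log\log\log n$, and this is optimal for $u\ge1$. The first threshold was previously known for a fixed prime, while the whole cokernel was understood only for i.i.d.\ entries with $\al_n\ge n^{-1+\ep}$. We also prove the sharp finite field theorem uniformly in the prime, and we describe the cokernel of a random $0/1$ matrix inside the critical window.
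\end{abstract}
\maketitle

\section{Introduction} \label{Sec1}

Let $\M_{n\times N}(R)$ be the set of $n\times N$ matrices over a commutative ring $R$. The \emph{cokernel} of $A\in\M_{n\times N}(R)$ is $\cok(A):=R^n/AR^N$. We write $\fp$ for the field of prime order $p$, $\zp$ for the $p$-adic integers, and $\zeta$ for the Riemann zeta function, with the convention $\zeta(1)^{-1}=0$.

Fix an integer $u\ge0$. As $n\to\infty$, the cokernel of a Haar-random matrix in $\M_{n\times(n+u)}(\zp)$ converges in distribution to a random finite abelian $p$-group $G_{p,u}$ with the Cohen--Lenstra law
\begin{equation} \label{eq_Haar}
\bP(G_{p,u}\cong B)=\frac{1}{|B|^u|\Aut(B)|}\prod_{i=u+1}^\infty(1-p^{-i}).
\end{equation}
This is due to Friedman and Washington \cite{FW89} for $u=0$; see \cite[Corollary 3.4]{Woo19} for general $u$.

The limit is insensitive to the distribution of the entries, provided that they are not too close to being constant. A random matrix over $\fp$ is called \emph{$\al$-balanced} if its entries are independent and each of them takes each value with probability at most $1-\al$. A random integral matrix is \emph{$\al$-balanced at $p$} if its entries are independent and its reduction modulo $p$ is $\al$-balanced. It is \emph{$\al$-balanced} if this holds at every prime. Different entries may have different laws.

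Wood \cite[Open Problem 3.3]{Woo23} asked how small $\al$ may be. Lee \cite{Lee25} proved the following theorem for $\al_n=c\log n/n$ with $c>1$, and Shen \cite{She26a} obtained the form stated here.

\begin{thm} \label{thm_LS}
(\cite[Theorem 1.3]{Lee25}, \cite[Theorem 1.1]{She26a}) Fix a prime $p$ and suppose that $n\al_n-\log n\to\infty$. If $A(n)\in\M_{n\times n}(\fp)$ is $\al_n$-balanced, then for every $k\ge0$,
$$
\lim_{n\to\infty}\bP(\rank(A(n))=n-k)=\mu_p(k):=p^{-k^2}\frac{\prod_{j=1}^\infty(1-p^{-j})}{\prod_{j=1}^k(1-p^{-j})^2}.
$$
\end{thm}

Jung, Lee and Yu \cite{JLY26} treated nonsymmetric, symmetric and alternating matrices over $\zp$ for $c>1$, and Shen \cite[Theorem 1.4]{She26b} reached the condition $n\al_n-\log n\to\infty$ for nonsymmetric matrices over $\zp$. For earlier work on special i.i.d.\ models over finite fields, see \cite{Bal68, BKW97, Coo00}. The same threshold governs the invertibility of random $0/1$ matrices over $\bR$, by Basak and Rudelson \cite{BR21}.

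The results of \cite{JLY26, Lee25, She26a, She26b} see only finitely many primes. To decide whether an integral matrix is surjective, or has cyclic cokernel, one must control all primes at once. Nguyen and Wood did so in the following range.

\begin{thm} \label{thm_NW}
(\cite[Theorems 1.1 and 1.2]{NW22}) Fix $u\ge0$ and $\ep,T>0$. Let $A(n)\in\M_{n\times(n+u)}(\bZ)$ be $n^{-1+\ep}$-balanced, with i.i.d.\ entries of absolute value at most $n^T$. Then for every finite abelian group $B$,
\begin{align}
\lim_{n\to\infty}\bP(\cok(A(n))\cong B)&=\frac{1}{|B|^u|\Aut(B)|}\prod_{k=u+1}^\infty\zeta(k)^{-1}, \label{eq_B}\\
\lim_{n\to\infty}\bP(\cok(A(n))\text{ is cyclic})&=\prod_p\left(1+\frac{1}{p^{u+1}(p-1)}\right)\prod_{k=u+2}^\infty\zeta(k)^{-1}. \label{eq_cyc}
\end{align}
\end{thm}

Finding the sharp threshold in Theorem \ref{thm_NW} was raised as a problem in \cite[Section 1]{JLY26}. We solve this problem, and we also remove the assumption that the entries are identically distributed.

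For $a\ge2$, let $\nu_{u,a}$ be the law of $\bigoplus_{p\mid a}G_{p,u}/aG_{p,u}$ with independent summands. Put $\kappa_0=1$ and $\kappa_u=0$ for $u\ge1$. We call a sequence $(\Gamma_n)$ of random finitely generated abelian groups \emph{$u$-universal} if
\begin{enumerate}[label=(U\arabic*)]
\item $\Gamma_n$ is finite with probability $1-o(1)$;
\item for every $a\ge2$, the law of $\Gamma_n/a\Gamma_n$ converges to $\nu_{u,a}$;
\item $\displaystyle\lim_{P\to\infty}\limsup_{n\to\infty}\bP(\dim_{\fp}\Gamma_n/p\Gamma_n>\kappa_u\text{ for some prime }p>P)=0$.
\end{enumerate}

\begin{thm} \label{thm_main}
Fix $u\ge0$ and $T>0$, and let $A(n)\in\M_{n\times(n+u)}(\bZ)$ be $\al_n$-balanced for all large $n$. Assume that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $|A(n)_{ij}|\le T$ for all $i,j$, and $n\al_n-\log n\to\infty$;
\item $|A(n)_{ij}|\le n^T$ for all $i,j$, and $n\al_n-\log n-2\log\log n+\log\log\log n\to\infty$.
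\end{enumerate}
Then $(\cok(A(n)))$ is $u$-universal. In particular, \eqref{eq_B} and \eqref{eq_cyc} hold.
\end{thm}

Condition (b) includes $\al_n=c\log n/n$ for every $c>1$. Its lower order terms, which are invisible at any fixed prime, cannot be removed.

\begin{prop} \label{prop_sharp}
Fix $s\in\bR$ and $T>0$.
\begin{enumerate}[label=(\alph*)]
\item For $u\ge0$ and $n\al_n=\log n+s$, there are $\al_n$-balanced $n\times(n+u)$ matrices with i.i.d.\ entries in $\{0,1\}$ whose cokernels violate (U1).
\item For $u\ge1$ and $n\al_n=\log n+2\log\log n-\log\log\log n+s$, there are $\al_n$-balanced $n\times(n+u)$ matrices with i.i.d.\ entries in $[0,n^T]$ whose cokernels violate (U3).
\end{enumerate}
\end{prop}

We do not know whether the lower order terms in Theorem \ref{thm_main}(b) are optimal when $u=0$.

Over finite fields, our method shows that the prime in Theorem \ref{thm_LS} need not be fixed. Estimates uniform in $p$ were previously obtained for i.i.d.\ entries with $\al_n\ge C\log n/n$, where $C$ is a large constant \cite{NP20, NW22}.

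\begin{thm} \label{thm_ff}
Let $(p_n)$ be any sequence of primes and suppose that $n\al_n-\log n\to\infty$. If $A(n)\in\M_{n\times n}(\bF_{p_n})$ is $\al_n$-balanced, then
$$
\lim_{n\to\infty}\sum_{k\ge0}\left|\bP(\rank(A(n))=n-k)-\mu_{p_n}(k)\right|=0.
$$
\end{thm}

The method also works inside the critical window. For the $0/1$ matrices used as counterexamples in \cite{Lee25}, zero rows and zero columns turn out to be the only source of nonuniversality.

\begin{thm} \label{thm_window}
Fix $u\ge0$ and $s\in\bR$, and put $\lambda=e^{-s}$. Let $A_s(n)\in\M_{n\times(n+u)}(\bZ)$ have independent entries equal to $1$ with probability $(\log n+s)/n$ and to $0$ otherwise. The numbers of zero rows and zero columns of $A_s(n)$ converge to independent Poisson variables of mean $\lambda$. Conditioned on these numbers being $z$ and $z'$, the group $\cok(A_s(n))$ has free rank $\max(z,z'-u)$ with probability $1-o(1)$, and its torsion subgroups form a $|u+z-z'|$-universal sequence. In particular,
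$$
\lim_{n\to\infty}\bP(A_s(n):\bZ^{n+u}\to\bZ^n\text{ is surjective})=e^{-2\lambda}\sum_{j=0}^{u-1}\frac{\lambda^j}{j!}\prod_{k=u-j+1}^\infty\zeta(k)^{-1}.
$$
\end{thm}

We now outline the paper. Section \ref{Sub21} states three estimates from which our theorems follow. The first, proved in Section \ref{Sub22} by a supermartingale argument, excludes kernel vectors of small support modulo all primes. This is the only place where the exact threshold matters.

The main work is in Section \ref{Sub23}, where we show that a column is unlikely to lie in the span of the others. We use the swapping method of Kahn, Koml\'os and Szemer\'edi \cite{KKS95}, which was developed further by Tao and Vu \cite{TV07} and applied to cokernels by Maples \cite{Map13} and by Nguyen and Paquette \cite{NP20}. That method replaces some columns by sparser copies. When $\al_n\sim\log n/n$, such a copy is constant with probability much larger than $1/n$, which is too crude for a sum over about $n$ primes. We modify the method in two ways.
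\begin{enumerate}
\item The replacement vectors are walks with $O(\log\log n)$ steps, none of which can be skipped. The number of steps and the number of replaced columns both depend on the subspace under consideration.
\item The replacement vectors are integral and do not depend on the prime. Summing over all primes then costs only the number of prime factors of one minor. This takes the place of the inverse Littlewood--Offord theorem and the lifting to characteristic zero used in \cite{NW22}.
\end{enumerate}

Section \ref{Sub24} deduces the other two estimates. There we average over the columns, as in \cite{RV08}, and keep track of the primes dividing a minor, as in \cite{NP20, NW22}. Section \ref{Sub25} completes the proofs of Theorems \ref{thm_main} and \ref{thm_ff}, and Section \ref{Sec3} proves Theorem \ref{thm_window} and Proposition \ref{prop_sharp}. No moments are computed, and the only earlier result on cokernels that we use is the Haar limit.

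\section{Proof of main theorems} \label{Sec2}

We first fix some conventions. Write $[n]:=\{1,\ldots,n\}$, and let $e_1,e_2,\ldots$ be the standard basis vectors. An $\al$-balanced matrix is $\al'$-balanced for all $\al'\le\al$, so in Theorems \ref{thm_main} and \ref{thm_ff} we may replace $\al_n$ by $\min(\al_n,(\log n+\sqrt{\log n})/n)$. Matrices over $\fp$ are lifted to matrices with entries in $\{0,\ldots,p-1\}$.

Accordingly, $M$ will denote a random $n\times N$ integral matrix with independent, finitely supported entries and columns $X_1,\ldots,X_N$. We assume throughout that $\al=\al_n$ and $N$ satisfy
$$
d:=n\al\sim\log n,\qquad N=n+O(1),
$$
and we put $\theta:=ne^{-d}$. Transposing $M$, or deleting boundedly many rows and columns, preserves these assumptions and multiplies $\theta$ by $1+o(1)$. All estimates are asserted for large $n$, uniformly in the primes and in the laws of the entries.

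Let $\rank_pM$ be the rank of $M$ modulo $p$, let $\rank_0M$ be its rank over $\bF_0:=\bQ$, and let $V_p(M)\subseteq\fp^n$ be its column span modulo $p$. Set $\delta:=1/100$. A vector of length $\ell$ is \emph{sparse} if it is nonzero and has at most $\delta\ell$ nonzero coordinates. Let $\mc{S}_p(M)$ be the event that the left or right kernel of $M$ modulo $p$ contains a sparse vector, and let $\mc{S}(M):=\bigcup_p\mc{S}_p(M)$. Finally, $\mc{Z}(M)\subseteq\mc{S}(M)$ is the event that $M$ has a zero row or a zero column.

\subsection{Reduction to three estimates} \label{Sub21}

The following lemma is a form of the extreme point reduction in \cite[Lemma 2.1]{Lee25}.

\begin{lem} \label{lem_two}
Let $\xi$ be a finitely supported random element of an abelian group, all of whose atoms have mass at most $1-\al$. Then $\xi$ has the law of $x+t\ep$, where $(x,t)$ is a random pair such that $x$ and $x+t$ are distinct points of the support of $\xi$, and $\ep$ is a Bernoulli$(\al)$ variable independent of $(x,t)$.
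\end{lem}

\begin{proof}
The probability vectors on the support of $\xi$ with all coordinates at most $1-\al$ form a polytope. At a vertex, at most one coordinate lies in $(0,1-\al)$, and at most one equals $1-\al$ because $\al<1/2$. Hence the nonzero coordinates of a vertex are $1-\al$ and $\al$. Write the law of $\xi$ as a convex combination of vertices.
\end{proof}

We call $M$ a \emph{two-point matrix} if $M_{ij}=x_{ij}+t_{ij}\ep_{ij}$, where $x_{ij},t_{ij}$ are fixed integers and the $\ep_{ij}$ are independent Bernoulli$(\al)$ variables. A prime is \emph{admissible} if it divides none of the $t_{ij}$. By conditioning on the pairs in Lemma \ref{lem_two}, upper bounds for probabilities reduce to two-point matrices in two situations.
\begin{enumerate}[label=(R\arabic*)]
\item If $M$ is $\al$-balanced at $p$ and the event depends only on $M$ modulo $p$, then we may assume that $M$ is a two-point matrix for which $p$ is admissible.
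\item If $M$ is $\al$-balanced and $|M_{ij}|\le n^T$, then we may assume that $M$ is a two-point matrix with $|M_{ij}|\le n^T$ and $0<|t_{ij}|\le2n^T$.
\end{enumerate}

Our three estimates are as follows.

\begin{thm} \label{thm_sparse}
Suppose that $\theta=O(1)$.
\begin{enumerate}[label=(\roman*)]
\item If $M$ is $\al$-balanced at $p$, then $\bP(\mc{S}_p(M))=O(\theta)$.
\item If $M$ is $\al$-balanced and satisfies (a) or (b) of Theorem \ref{thm_main}, then $\bP(\mc{S}(M))\to0$.
\item If the entries of $M$ are Bernoulli$(\al)$, then $\bP(\mc{S}(M)\setminus\mc{Z}(M))\to0$.
\end{enumerate}
\end{thm}

\begin{thm} \label{thm_one}
Fix $b\ge1$. If $M$ is $\al$-balanced at $p$, then for every integer $c\ge1$,
$$
\bP\left(\mc{S}_p(M)^c\cap\{\rank_pM\le\min(N-1,n-c)\}\right)\le1200\,(p^{-c}+n^{-b}).
$$
\end{thm}

\begin{thm} \label{thm_all}
Fix $u\ge0$, $T>0$ and an integer $P\ge1$. If $N=n+u$ and $M$ is $\al$-balanced with $|M_{ij}|\le n^T$, then
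$$
\bP\left(\mc{S}(M)^c\cap\{\rank_0M<n,\text{ or }\rank_pM<n-\kappa_u\text{ for some prime }p>P\}\right)\le\frac{1200}{P}+o(1).
$$
\end{thm}

\subsection{Proof of Theorem \ref{thm_sparse}} \label{Sub22}

Fix a set $S\subseteq[n]$ of size $k\ge1$, and let $M_S$ consist of the rows of $M$ indexed by $S$. For $p$ prime or $p=0$, let $U_j^p\subseteq\fp^S$ be the span of the first $j$ columns of $M_S$, and define
$$
\Psi_j^p:=\begin{cases}0&\text{if }e_i\in U_j^p\text{ for some }i\in S,\\ 2^{k-\dim U_j^p}&\text{otherwise}.\end{cases}
$$
Then $\Psi_0^p=2^k$, the sequence $(\Psi_j^p)_j$ is nonincreasing, and it is at least halved whenever the dimension grows. If $M$ has a left kernel vector modulo $p$ with support exactly $S$, then $\Psi_N^p\ge1$. Put
$$
k':=\min\left(k,\left\lfloor\tfrac{1}{2\al}\right\rfloor\right),\qquad q_k:=k'\al(1-k'\al).
$$

\begin{lem} \label{lem_super}
If $M$ is $\al$-balanced at a prime $p$, then
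$$
\bE(\Psi_j^p\mid X_1,\ldots,X_{j-1})\le(1-q_k)\Psi_{j-1}^p.
$$
The same inequality then holds for $\Psi^0$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem_two} over $\fp$, or over $\bQ$, to the entries of the $j$-th column of $M_S$. Condition on all the pairs and on all but $k'$ of the Bernoulli variables. The column becomes $D+\sum_{i\in S'}\ep_it_ie_i$, where $|S'|=k'$, the vector $D$ is fixed, and each $t_i$ is nonzero.

Suppose that $D\in U_{j-1}^p$. With probability $k'\al(1-\al)^{k'-1}\ge q_k$ exactly one $\ep_i$ equals $1$, and then $\Psi_j^p=0$. Now suppose that $D\notin U_{j-1}^p$. With probability at least $1-k'\al$ all $\ep_i$ vanish, and then $\Psi_j^p\le\Psi_{j-1}^p/2$. Since $(1-k'\al)/2\ge q_k$, the inequality holds in both cases.
\end{proof}

In particular,
\begin{equation} \label{eq_alive}
\bP(\Psi_N^p\ge1)\le2^k(1-q_k)^N.
\end{equation}

\begin{lem} \label{lem_w}
Let $w_k:=\binom nk2^k(1-q_k)^{N-1}$. Then $w_k\le(15\theta)^k/k!$ for $k\le n/d^2$, and $w_k\le e^{-n/(20d)}$ for $n/d^2<k\le\delta n$. Consequently, if $\theta=O(1)$, then
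\begin{equation} \label{eq_sumw}
\sum_{1\le k\le\delta n}k^4w_k=O(\theta).
\end{equation}
\end{lem}

\begin{proof}
If $k\le n/d^2$, then $k\al\le1/d$ and $(N-1)q_k\ge k(d-2)$. Hence $w_k\le(2e^2\theta)^k/k!$. If $n/d^2<k\le\delta n$, then
$$
\log\left(\binom nk2^k\right)\le k\log\frac{2en}{k}\le\frac{\min(kd,n)}{10},
$$
because $\log(2ed^2)\le d/10$ and $\delta\log(2e/\delta)<1/10$. Moreover $q_k\ge\min(k\al,1)/5$. Therefore $\log w_k\le-\min(kd,n)/20\le-n/(20d)$. The last assertion follows, since $\theta=n^{o(1)}$.
\end{proof}

Let $E_S$ be the event that $U_N^0=\bQ^S$ and $\Psi_N^p\ge1$ for some prime $p$.

\begin{lem} \label{lem_ES}
If $M$ is $\al$-balanced and $|M_{ij}|\le H$, where $1\le H\le n^T$, then
$$
\bP(E_S)\le\min\left((kH)^k,\ C_Tk^2\frac{(\log n)^2}{\log\log n}\right)2^k(1-q_k)^{N-1},
$$
where $C_T$ depends only on $T$.
\end{lem}

\begin{proof}
Every minor of $M_S$ has absolute value at most $(kH)^k$. A prime that witnesses $E_S$ divides a nonzero minor, so the first bound follows from \eqref{eq_alive}.

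For the second bound, write $q=q_k$. The primes $p\le\log n$ contribute at most $(\log n)2^k(1-q)^N$. For $p>\log n$, let $\tau_p$ be the least $j$ with $\dim U_j^p<\dim U_j^0$. If $p$ witnesses $E_S$, then $\tau_p\le N$. The primes with $\tau_p=j$ all divide one nonzero minor, so there are at most $L:=k\log(kH)/\log\log n$ of them.

Suppose that $\tau_p=j$. Then $\dim U_{j-1}^p=\dim U_{j-1}^0$, and the $j$-th column raises the dimension over $\bQ$. If $e_i\in U_{j-1}^0$, then $e_i\in U_{j-1}^p$, because the rank of an integral matrix modulo $p$ never exceeds its rational rank. Hence
$$
\Psi_j^p\le\Psi_{j-1}^p\le\Psi_{j-1}^0\le2(\Psi_{j-1}^0-\Psi_j^0).
$$
Put $\psi_j:=\bE\Psi_j^0\le2^k(1-q)^j$. Applying Lemma \ref{lem_super} after time $j$, and then summing by parts, we obtain
\begin{align*}
\sum_{p>\log n}\sum_{j=1}^N\bP(\tau_p=j,\ \Psi_N^p\ge1)
&\le2L\sum_{j=1}^N(1-q)^{N-j}(\psi_{j-1}-\psi_j)\\
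&\le2L\left((1-q)^{N-1}\psi_0+q\sum_{j=1}^{N-1}(1-q)^{N-j-1}\psi_j\right)\\
&\le2L(1+Nq)\,2^k(1-q)^{N-1}.
\end{align*}
It remains to note that $L\le(T+1)k\log n/\log\log n$ and $Nq\le2k\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sparse}]
By transposition, it is enough to consider left kernels. Part (i) follows from \eqref{eq_alive} and \eqref{eq_sumw}.

Suppose that $S$ is the support of a sparse left kernel vector modulo some prime. If the rows of $M_S$ are independent over $\bQ$, then $E_S$ occurs. If they are dependent, then a primitive integral relation among them reduces to a sparse left kernel vector modulo $2$. By (i), part (ii) will therefore follow once we show that $\sum_{|S|\le\delta n}\bP(E_S)\to0$.

Under (b), Lemma \ref{lem_ES} and \eqref{eq_sumw} bound this sum by $O(\theta(\log n)^2/\log\log n)$, which tends to $0$. Under (a), the quantity $H$ is constant and $\theta\to0$. Using the first bound of Lemma \ref{lem_ES} for $k\le\log n$ and the second for $k>\log n$, we bound the sum by
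$$
\sum_{k\ge1}(15eH\theta)^k+O\Bigl(\sum_{k\le\delta n}k^4w_k\Bigr)=O(\theta).
$$

For (iii), suppose that $M$ has no zero row and that $S$ is the support of a left kernel vector modulo some prime. Then no column of $M_S$ has exactly one nonzero entry, and some column has at least two. For $k\le n/d^2$, this has probability at most $N(k\al)^2(1-q_k)^{N-1}$. The sum over these $S$ is $O(N\al^2)=o(1)$ by \eqref{eq_sumw}. We may thus assume that all left kernel vectors, modulo all primes, have more than $n/d^2$ nonzero coordinates. If one of them is sparse, then by the dichotomy above there is a set $S$ with $n/d^2<|S|\le\delta n$ for which $E_S$ occurs or $\Psi_N^2\ge1$. By \eqref{eq_alive} and Lemmas \ref{lem_w} and \ref{lem_ES}, this has probability at most $n^{O(1)}e^{-n/(20d)}=o(1)$.
\end{proof}

\subsection{Structured column spans} \label{Sub23}

In this subsection $M$ is a two-point matrix, $p$ is an admissible prime, and $b\ge1$ is fixed. Put
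$$
m:=\lfloor\sqrt{\log n}\rfloor,\qquad K_0:=\lceil\log\log n\rceil.
$$
The $j$-th column is \emph{regular} if $\sum_i\ep_{ij}\ge4m$. A column is irregular with probability at most $4m\,d^{4m}(1-\al)^{n-4m}=n^{-1+o(1)}$. Hence the event $\mc{R}$ that at most $\sqrt n$ columns are irregular satisfies
\begin{equation} \label{eq_R}
\bP(\mc{R}^c)\le\left(eNn^{-3/2+o(1)}\right)^{\sqrt n}\le e^{-\sqrt n}.
\end{equation}

A \emph{step of type $j$} is the random integral vector
$$
\Delta=t_{i_1j}e_{i_1}-t_{i_2j}e_{i_2}+\eta\,t_{i_3j}e_{i_3}.
$$
Here the \emph{indices} $i_1,i_2,i_3$ are uniform in $[n]$, the variable $\eta$ takes the values $0,1,-1$ with probabilities $\frac34,\frac18,\frac18$, and all four are independent. The law of $\Delta$ does not depend on $p$. For $v\in\fp^n$, let
$$
\phi_j(v):=\frac1n\sum_{i=1}^ne^{2\pi\mathrm{i}\,t_{ij}v_i/p},\qquad
\Phi_j(v):=\bE\,e^{2\pi\mathrm{i}\,v\cdot\Delta/p}=|\phi_j(v)|^2\,\frac{3+\re\phi_j(v)}{4}\in[0,1].
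$$
For a subspace $V\subseteq\fp^n$ and independent steps $\Delta_1,\Delta_2,\ldots$ of type $j$, define
$$
f_j(k):=\bP(\Delta_1+\cdots+\Delta_k\in V)=\frac{1}{|V^\perp|}\sum_{v\in V^\perp}\Phi_j(v)^k,\qquad
\rho(V):=\max_{j\in[N]}f_j(m),
$$
where integral vectors are reduced modulo $p$. The function $f_j$ is nonincreasing. Fourier inversion and Jensen's inequality give, for all $y\in\fp^n$ and $0\le\ell<k$,
\begin{equation} \label{eq_f}
\bP(y+\Delta_1+\cdots+\Delta_k\in V)\le f_j(k),\qquad f_j(k-\ell)\le f_j(k)^{1-\ell/k}.
\end{equation}

\begin{lem} \label{lem_dom}
For every $j$ and $V$, we have $\bP(X_j\in V\text{ and column }j\text{ is regular})\le3\rho(V)$.
\end{lem}

\begin{proof}
Let $\beta:=\al/(1-\al)$. Independent Poisson variables of mean $\beta$, conditioned to be at most $1$, are independent Bernoulli$(\al)$ variables. For $n$ such variables the conditioning event has probability at least $1-n\beta^2/2\ge2/3$. The probability in question is therefore at most $\frac32\bP(\tilde X\in V,\ J\ge4m)$, where
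$$
\tilde X=(x_{ij})_i+\sum_{\ell=1}^Jt_{i_\ell j}e_{i_\ell},
$$
the variable $J$ is Poisson of mean $n\beta$, and the $i_\ell$ are uniform in $[n]$, all independent.

Write $J=J_1+J_2$ with $J_1,J_2$ i.i.d.\ Poisson and independent of the $i_\ell$. Given any value $J\ge4m$, symmetry shows that $J_1\ge2m$ with probability at least $1/2$. Thus our probability is at most
$$
3\,\bP(\tilde X\in V,\ J_1\ge2m)\le\frac{3}{|V^\perp|}\sum_{v\in V^\perp}|\phi_j(v)|^{2m}\exp\left(-\frac{n\beta}{2}(1-\re\phi_j(v))\right).
$$
Since $n\beta\ge m$ and $e^{-y/2}\le1-y/4$ for $0\le y\le2$, the right side is at most $3f_j(m)$.
\end{proof}

We call $V$ \emph{structured} if $V^\perp$ contains no sparse vector and
$$
\rho(V)>\frac{2}{|V^\perp|}+n^{-b}.
$$
The next lemma shows that a short walk hits a structured subspace much more often than a long one. Its proof is a variant of the level set argument of Hal\'asz \cite{Hal77}.

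\begin{lem} \label{lem_gain}
If $V$ is structured and $f_j(m)=\rho(V)$, then $f_j(3K_0)\ge m^{1/5}f_j(m)$.
\end{lem}

\begin{proof}
Omit the subscript $j$, and put $K=3K_0$, $\sigma=m^{-1/4}$ and $\sigma'=(2K)^{-1/2}$. The function
$$
\|v\|:=(1-\Phi(v))^{1/2}=\left(2\,\bE\sin^2\frac{\pi\,v\cdot\Delta}{p}\right)^{1/2}
$$
is even and satisfies the triangle inequality. Let $\mc{B}(y):=\{v\in V^\perp:\|v\|\le y\}$. On $\mc{B}(\sigma')$ we have $\Phi^K\ge1/2$, so $|\mc{B}(\sigma')|\le2|V^\perp|f(K)$.

Suppose that $\mc{B}(\sigma)$ contains some $w\ne0$. We have $\|v\|^2\ge(1-\re\phi(v))/4$. Since $p$ is admissible, the mean of $\phi(\ell w)$ over $\ell\in\fp$ is the proportion of zero coordinates of $w$, which is less than $1-\delta$. Hence $\|\ell w\|\ge\sqrt\delta/2\ge\sigma'$ for some $\ell$. The sequence $\|0\|,\|w\|,\|2w\|,\ldots$ changes by at most $\sigma$ at each step. So for each integer $h\ge0$ with $(4h+2)\sigma\le\sigma'$, there is a multiple $w_h$ of $w$ with $4h\sigma\le\|w_h\|\le(4h+1)\sigma$.

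On $w_h+\mc{B}(\sigma)$, the function $\|\cdot\|$ takes values in $[(4h-1)\sigma,(4h+2)\sigma]$. These translates are therefore disjoint subsets of $\mc{B}(\sigma')$, and there are at least $\sigma'/(8\sigma)$ of them. Whether or not $w$ exists, we conclude that
$$
|\mc{B}(\sigma)\setminus\{0\}|\le\frac{16\sigma}{\sigma'}|V^\perp|f(K).
$$
Outside $\mc{B}(\sigma)$ we have $\Phi^m\le e^{-(m-K)\sigma^2}\Phi^K$. As $K=O(\log m)$, it follows that
$$
f(m)\le\frac{1}{|V^\perp|}+\left(\frac{16\sigma}{\sigma'}+e^{-(m-K)\sigma^2}\right)f(K)\le\frac{f(m)}{2}+\frac{m^{-1/5}}{2}f(K). \qedhere
$$
\end{proof}

We next choose the length of the walk so that this gain outweighs the cost of swapping.

\begin{lem} \label{lem_indep}
For every structured $V$ there are integers $j\in[N]$, $K\in[3K_0]$ and $r\in[n^{3/4},n/12]$ with the following property. Let $Y_1,\ldots,Y_r$ be independent, each a sum of $K$ independent steps of type $j$. Then the probability $\gamma$ that they lie in $V$ and are linearly independent modulo $p$ satisfies
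$$
\binom Nr(3\rho(V))^r\le e^{-r}\gamma.
$$
\end{lem}

\begin{proof}
Choose $j$ with $f_j(m)=\rho(V)$, and write $f=f_j$. Put $\Lambda:=m^{1/6}$ and $g(k):=\log\frac{f(k)}{\Lambda f(m)}$. We have $g(K_0)\le b\log n<4^{K_0}$, while $g(3K_0)\ge1$ by Lemma \ref{lem_gain}. Hence $2g(K)\ge g(K-1)$ for some $K$ with $K_0<K\le3K_0$. This inequality says that
\begin{equation} \label{eq_scale}
R:=\frac{f(K-1)}{f(K)}\le\frac{f(K)}{\Lambda f(m)}.
\end{equation}
Since $f(K)\ge f(m)\ge n^{-b}$, the second part of \eqref{eq_f} gives $1\le R\le n^{b/K_0}$ and $f(K-2)\le n^{2b/K_0}f(K)$. Thus $r:=\lfloor n/(12KR)\rfloor=n^{1-o(1)}$ lies in the required range.

Let $Y$ be a sum of $K$ independent steps, and let $U\subseteq V$ be a subspace of dimension less than $r$. If $Y\equiv0\pmod p$, then the first index of the first step equals one of the other $3K-1$ indices. Each such coincidence has probability $1/n$ and involves at most two steps. Conditioning on two steps and using \eqref{eq_f}, we get
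$$
\bP(Y\equiv0)\le\frac{3K}{n}f(K-2)\le\frac{f(K)}{4}.
$$
Now consider the position of the first nonzero coordinate of a vector in $U\setminus\{0\}$. By row reduction, these positions form a set of size $\dim U$. If $Y\in U\setminus\{0\}$, then one of the $3K$ indices of $Y$ belongs to this set. Conditioning on the step containing that index, we get
$$
\bP(Y\in U\setminus\{0\})\le\frac{3Kr}{n}f(K-1)\le\frac{f(K)}{4}.
$$
Therefore $\bP(Y\in V\setminus U)\ge f(K)/2$. Exposing $Y_1,\ldots,Y_r$ in turn gives $\gamma\ge(f(K)/2)^r$.

Finally, $\binom Nr\le(eN/r)^r\le(36KR)^r$. By \eqref{eq_scale},
$$
\binom Nr\frac{(3f(m))^r}{\gamma}\le\left(\frac{216KRf(m)}{f(K)}\right)^r\le\left(\frac{216K}{\Lambda}\right)^r\le e^{-r}. \qedhere
$$
\end{proof}

\begin{prop} \label{prop_swap}
Let $M$ be a two-point matrix.
\begin{enumerate}[label=(\roman*)]
\item For every admissible $p$, the probability that $V_p(M)$ is structured or $\mc{R}$ fails is at most $2e^{-\sqrt n}$.
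\item Suppose that $|M_{ij}|\le n^T$ and $|t_{ij}|\le2n^T$. With probability at least $1-2e^{-\sqrt n}$, the event $\mc{R}$ holds and there is no admissible $p$ for which $\rank_pM<\rank_0M$ and $V_p(M)$ is structured.
\end{enumerate}
\end{prop}

\begin{proof}
We prove both parts together; in (i) only the given prime is considered. To each pair $(p,V)$ with $V$ structured, assign a triple $(j,K,r)$ by Lemma \ref{lem_indep}. There are at most $n^3$ triples. Fix one, consider only the pairs assigned to it, and take $Y_1,\ldots,Y_r$ as in that lemma, independent of $M$. The same integral vectors $Y_i$ serve for all these pairs. Put $r':=r-\lceil\sqrt n\rceil$.

For $I\subseteq[N]$ with $|I|=r'$, let $M(I)$ be the matrix with columns $Y_1,\ldots,Y_r$ and $X_\ell$, $\ell\notin I$. Define
$$
E_{p,V}:=\mc{R}\cap\{V_p(M)=V\},\qquad E_{p,V,I}:=\{V_p(M(I))=V\}.
$$
In (ii), add the condition $\rank_0M>\dim V$ to the first event and the condition $\rank_0M(I)>\dim V$ to the second.

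Suppose that $E_{p,V}$ occurs and that the $Y_i$ are linearly independent elements of $V$. Extend them to a basis of $V$ using $\dim V-r$ columns of $M$. In (ii), use one further column outside the rational span of these $\dim V$ vectors. In both cases at most $\rank_0M-r\le N-r$ columns have been used. So at least $r'$ of the unused columns are regular, and we let $I$ index $r'$ of them. Then $E_{p,V,I}$ occurs, and every column indexed by $I$ is regular and lies in $V$.

For fixed $I$, the columns indexed by $I$ are independent of $M(I)$. Lemma \ref{lem_dom} therefore yields
$$
\gamma\,\bP(E_{p,V})\le(3\rho(V))^{r'}\sum_{|I|=r'}\bP(E_{p,V,I}).
$$
Using Lemma \ref{lem_indep}, together with $\rho(V)\ge n^{-b}$ and $\binom N{r'}\le\binom Nr$, we obtain
\begin{equation} \label{eq_swap}
\bP(E_{p,V})\le n^{b\lceil\sqrt n\rceil}e^{-n^{3/4}}\binom{N}{r'}^{-1}\sum_{|I|=r'}\bP(E_{p,V,I}).
\end{equation}

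For fixed $p$ and $I$, the events $E_{p,V,I}$ are disjoint. In (ii), a prime for which one of them occurs divides every minor of $M(I)$ of order $\rank_0M(I)$. One of these minors is nonzero, and its absolute value is at most $n^{(T+2)n}$, so there are at most $n^2$ such primes. In both parts we thus have $\sum_{p,V}\bP(E_{p,V,I})\le n^2$. Summing \eqref{eq_swap} over all pairs and all triples gives at most
$$
n^{5+b\lceil\sqrt n\rceil}e^{-n^{3/4}}\le e^{-\sqrt n}.
$$
Together with \eqref{eq_R}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorems \ref{thm_one} and \ref{thm_all}} \label{Sub24}

Write $M^{[j]}$ for $M$ with its $j$-th column deleted. Note that $V_p(M)^\perp$ is the left kernel of $M$ modulo $p$.

\begin{proof}[Proof of Theorem \ref{thm_one}]
We use (R1). Let $F_j$ be the event that column $j$ is regular, $X_j\in V_p(M^{[j]})$, and $\rho(V_p(M^{[j]}))\le2p^{-c}+n^{-b}$. Conditioning on $M^{[j]}$ and applying Lemma \ref{lem_dom}, we get $\bP(F_j)\le3(2p^{-c}+n^{-b})$.

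Suppose that the event in the theorem occurs, that $\mc{R}$ holds, and that $V_p(M)$ is not structured. Then $\rho(V_p(M))\le2p^{-c}+n^{-b}$. Since $\rank_pM<N$, there is a nonzero right kernel vector modulo $p$, and it is not sparse. For each $j$ in its support, $V_p(M^{[j]})=V_p(M)$. Hence at least $\delta N-\sqrt n\ge\delta N/2$ of the events $F_j$ occur. By Markov's inequality and Proposition \ref{prop_swap}(i), the required probability is at most
$$
\frac6\delta(2p^{-c}+n^{-b})+2e^{-\sqrt n}\le1200\,(p^{-c}+n^{-b}). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_all}]
Put $Q:=n^{T+2}$ and $b:=T+3$. Call a prime $p$ \emph{exceptional} if $\rank_pM<n-\kappa_u$, that is, if $\rank_pM\le\min(n-1,N-2)$. Apply Theorem \ref{thm_one} to the transpose of $M$ with $c=2$. It shows that the exceptional primes in $(P,Q]$ contribute at most
$$
1200\sum_{P<p\le Q}(p^{-2}+n^{-b})\le\frac{1200}{P}+o(1).
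$$
If $\rank_0M<n$, then $\rank_pM<n$ for every $p$. Theorem \ref{thm_one} for the transpose, with $c=1$ and one prime $p>n$, shows that this case contributes $O(1/n)$.

It remains to bound the probability that $\mc{S}(M)$ fails, $\rank_0M=n$, and some $p>Q$ is exceptional. We use (R2), so that all primes $p>Q$ are admissible. Let $F_j$ be the event that column $j$ is regular and that some prime $p>Q$ satisfies
$$
\rank_pM^{[j]}<\rank_0M^{[j]},\qquad\rho(V_p(M^{[j]}))\le3/Q,\qquad X_j\in V_p(M^{[j]}).
$$
Given $M^{[j]}$, the primes satisfying the first condition all divide one nonzero minor, so there are $O(n\log n)$ of them. By Lemma \ref{lem_dom}, $\bP(F_j)=O(n\log n/Q)=o(1)$.

Suppose that the remaining event occurs, with exceptional prime $p>Q$, and that the conclusion of Proposition \ref{prop_swap}(ii) holds. Then $\rho(V_p(M))\le2/p+n^{-b}\le3/Q$. Choose a nonzero right kernel vector $w$ modulo $p$. When $u\ge1$, take $w$ to be the reduction of a primitive integral right kernel vector. For $j$ in the support of $w$, we have $V_p(M^{[j]})=V_p(M)$. Moreover, $\rank_0M^{[j]}$ equals $n$ if $u\ge1$ and $n-1$ if $u=0$, so in both cases it exceeds $\rank_pM$. As $w$ is not sparse, at least $\delta N/2$ of the events $F_j$ occur. By Markov's inequality, this has probability $o(1)$.
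\end{proof}

\subsection{Proof of Theorems \ref{thm_main} and \ref{thm_ff}} \label{Sub25}

We obtain the limit at finitely many primes by exposing the last few columns, in the spirit of \cite{Map13}. Let $M^{(k)}$ consist of the first $n-k$ columns of $M$. The events $\mc{E}$ in the next lemma are included for use in Section \ref{Sec3}.

\begin{lem} \label{lem_local}
Fix $u\ge0$ and $a\ge2$. Let $N=n+u$, let $M$ be $\al$-balanced at every prime $p\mid a$, and let $\mc{E}=\mc{E}_n$ be events. Suppose that for every fixed $k\ge1$ there are events $\mc{E}^{(k)}$, determined by $M^{(k)}$ and disjoint from $\bigcup_{p\mid a}\mc{S}_p(M^{(k)})$, such that $\bP(\mc{E}\,\triangle\,\mc{E}^{(k)})\to0$. Then for every finite abelian group $B$,
$$
\bP(\mc{E}\cap\{\cok(M)\otimes\bZ/a\bZ\cong B\})=\bP(\mc{E})\,\nu_{u,a}(B)+o(1).
$$
\end{lem}

\begin{proof}
Fix $k$. By Theorem \ref{thm_one}, the probability that $\mc{E}^{(k)}$ holds while the columns of $M^{(k)}$ are dependent modulo some $p\mid a$ is at most $1200\sum_{p\mid a}p^{-k}+o(1)$. Condition on a value of $M^{(k)}$ for which $\mc{E}^{(k)}$ holds and there is no such dependence. Then $\Gamma:=\cok(M^{(k)})\otimes\bZ/a\bZ$ is isomorphic to $(\bZ/a\bZ)^k$.

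A nontrivial character of $\Gamma$ has the form $\chi(y)=e^{2\pi\mathrm{i}\,v\cdot y/a}$, where $v$ is a nonzero left kernel vector of $M^{(k)}$ modulo $a$. Some multiple of $v$ has prime order $p$, and this multiple equals $(a/p)v'$ for a nonzero left kernel vector $v'$ modulo $p$. Hence $v$ has more than $\delta n$ nonzero coordinates.

Let $\omega\ne1$ be an $a$-th root of unity, and let $\xi,\xi'$ be independent copies of an entry of $M$. They are incongruent modulo a given prime factor of the order of $\omega$ with probability at least $\al$. Thus, as in \cite[Lemma 2.2]{Woo19},
$$
|\bE\,\omega^\xi|^2=\bE\re\omega^{\xi-\xi'}\le1-\al\left(1-\cos\frac{2\pi}{a}\right)\le1-\frac{8\al}{a^2}.
$$
It follows that $|\bE\chi(X_j)|\le e^{-4\delta d/a^2}=o(1)$ for every $j>n-k$. The images in $\Gamma$ of the last $k+u$ columns are therefore within total variation distance $o(1)$ of independent uniform elements.

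Let $W_k$ be uniform in $\M_{k\times(k+u)}(\bZ/a\bZ)$. We have shown that
$$
\limsup_{n\to\infty}\left|\bP(\mc{E}\cap\{\cok(M)\otimes\bZ/a\bZ\cong B\})-\bP(\mc{E})\,\bP(\cok(W_k)\cong B)\right|\le1200\sum_{p\mid a}p^{-k}.
$$
By \eqref{eq_Haar} and the Chinese remainder theorem, $\bP(\cok(W_k)\cong B)\to\nu_{u,a}(B)$ as $k\to\infty$. Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $M=A(n)$ and $\Gamma_n=\cok(M)$. Theorems \ref{thm_sparse}(ii) and \ref{thm_all} give (U1) and (U3). For (U2), apply Lemma \ref{lem_local} with $\mc{E}$ the whole probability space and $\mc{E}^{(k)}=\bigcap_{p\mid a}\mc{S}_p(M^{(k)})^c$. Its hypothesis holds by Theorem \ref{thm_sparse}(i), because $\theta\to0$.

We now check that \eqref{eq_B} and \eqref{eq_cyc} hold for any $u$-universal sequence. Let $P\ge\max(|B|,2)$ and $a=|B|\prod_{p\le P}p$. Then $\Gamma_n/a\Gamma_n\cong B$ if and only if $\Gamma_n\otimes\zp\cong B\otimes\zp$ for all $p\le P$. By (U2), the probability of this event tends to
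$$
\frac{1}{|B|^u|\Aut(B)|}\prod_{p\le P}\prod_{i=u+1}^\infty(1-p^{-i}).
$$
If $u=0$, this expression tends to $0$ as $P\to\infty$, which proves \eqref{eq_B}. If $u\ge1$, then $\Gamma_n\cong B$ exactly when this event occurs and $\Gamma_n/p\Gamma_n=0$ for all $p>P$. So \eqref{eq_B} follows from (U3).

Similarly, $\Gamma_n$ is cyclic if and only if $\dim_{\fp}\Gamma_n/p\Gamma_n\le1$ for all $p$. Summing \eqref{eq_Haar} over cyclic $p$-groups gives
$$
\bP(G_{p,u}\text{ is cyclic})=\left(1+\frac{1}{p^{u+1}(p-1)}\right)\prod_{i=u+2}^\infty(1-p^{-i}).
$$
Hence \eqref{eq_cyc} follows from (U2) and (U3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ff}]
By passing to subsequences, we may assume that $p_n$ is constant or tends to infinity. If $p_n=p$, apply Lemma \ref{lem_local} with $a=p$ and $u=0$, as in the previous proof. The law of the corank converges pointwise, and hence in total variation, to the limit $\mu_p$ of the uniform model. If $p_n\to\infty$, then Theorems \ref{thm_sparse}(i) and \ref{thm_one} give
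$$
\bP(\rank(A(n))<n)=O\left(\theta+\frac{1}{p_n}+\frac1n\right)\to0,
$$
and also $\mu_{p_n}(0)\to1$.
\end{proof}

\section{The critical window and sharpness} \label{Sec3}

\begin{proof}[Proof of Theorem \ref{thm_window}]
First let $M$ be an $n\times N$ matrix with Bernoulli$(\al)$ entries, where $N=n+O(1)$ and $n\al=\log n+s+o(1)$. The expected number of ways to choose $z$ zero rows and $z'$ zero columns of $M$ is
$$
\binom nz\binom N{z'}(1-\al)^{zN+z'n-zz'}\longrightarrow\frac{\lambda^{z+z'}}{z!\,z'!}.
$$
This proves the joint Poisson limit. In particular, $\bP(\mc{Z}(M)^c)\to e^{-2\lambda}>0$.

We claim that if $N=n+u'$ with $u'\ge0$ fixed, then the groups $\cok(M)$, conditioned on $\mc{Z}(M)^c$, are $u'$-universal. Properties (U1) and (U3) follow from Theorems \ref{thm_sparse}(iii) and \ref{thm_all}. For (U2), fix $k$. The events $\mc{Z}(M)$ and $\mc{Z}(M^{(k)})$ can differ only if one of the last $k+u'$ columns is zero, or if some nonzero row vanishes on the first $n-k$ columns. This has probability at most
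$$
(k+u')(1-\al)^n+n(1-\al)^{n-k}(k+u')\al=o(1).
$$
By Theorem \ref{thm_sparse}(iii), Lemma \ref{lem_local} therefore applies with $\mc{E}=\mc{Z}(M)^c$ and $\mc{E}^{(k)}=\mc{S}(M^{(k)})^c$. This proves the claim.

Now condition on the sets of zero rows and zero columns of $A_s(n)$, of sizes $z$ and $z'$, and delete them. The remaining matrix $A'$ is an $(n-z)\times(n+u-z')$ Bernoulli matrix conditioned to have no zero row or column, and $\cok(A_s(n))\cong\bZ^z\oplus\cok(A')$. Put $u'=u+z-z'$.

If $u'\ge0$, the claim applies to $A'$, and the free rank of $\cok(A_s(n))$ is $z$ with probability $1-o(1)$. If $u'<0$, the claim applies to the transpose $A'^{\top}$. Whenever $\cok(A'^{\top})$ is finite, the Smith normal form shows that $\cok(A')\cong\bZ^{|u'|}\oplus\cok(A'^{\top})$, so the free rank of $\cok(A_s(n))$ is $z'-u$. This proves the description of the cokernel.

Finally, surjectivity requires $z=0$ and $z'\le u$. The stated formula follows from \eqref{eq_B} for the trivial group, the term $z'=u$ being zero.
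\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_sharp}]
For (a), take $A_s(n)$. It has a zero row, and hence an infinite cokernel, with probability tending to $1-e^{-\lambda}>0$.

For (b), put $\ell=\log n$, $D=\lceil\ell\rceil$ and $L=\lfloor T\ell/(3\log\ell)\rfloor$. For large $n$, the interval $(\ell,\ell^3]$ contains $L$ disjoint sets of $D$ primes each. Let $\beta=\al_nD/(D-1)$. Define $\xi$ to be $0$ with probability $1-\beta$, and otherwise to be the product of $L$ primes, chosen independently and uniformly, one from each set. Then $0\le\xi\le\ell^{3L}\le n^T$. For every prime $p$,
$$
\bP(p\mid\xi)\le1-\beta+\frac\beta D=1-\al_n,
$$
and every other residue class has probability at most $\beta\le1-\al_n$. A matrix with i.i.d.\ entries distributed as $\xi$ is thus $\al_n$-balanced.

We have $n\beta=n\al_n+1+o(1)$. The probability that a given row has exactly two nonzero entries, and that these have a common prime factor, is therefore
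$$
\binom{n+u}{2}\beta^2(1-\beta)^{n+u-2}\left(1-\left(1-\frac1D\right)^L\right)\sim\frac{\ell^2}{2}\cdot\frac{e^{-s-1}\log\ell}{n\ell^2}\cdot\frac{T}{3\log\ell}=\frac{Te^{-s-1}}{6n}.
$$
The rows are independent, so such a row exists with probability tending to $1-\exp(-Te^{-s-1}/6)>0$. It vanishes modulo a prime $p>\log n$, and then the cokernel surjects onto $\fp$. Since $\kappa_u=0$, property (U3) fails.
\end{proof}

\end{document}
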